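# Nozières–Schmitt-Rink Theory with Error Bounds from the Untruncated Multi-Regulator Renormalization Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We control the multi-regulator functional renormalization group (MR-FRG) for fermions with a contact attraction without truncating it. The fermion and vertex regulators are matched so that the Nozières–Schmitt-Rink (NSR) solution stays constant along the flow. The remaining flow is closed by correlation inequalities. For $N$ flavors above the Thouless temperature, at any scattering length and any degeneracy, we prove that the NSR theory gives the pair propagator, the pressure and the density up to errors $O(N^{-1/2})$, $O(N^{-1})$ and $O(N^{-1/7})$. We also establish the first correction to the NSR pressure. All bounds are uniform in the volume and in the ultraviolet cutoff.

## 1. Introduction

The functional renormalization group (FRG) [1] turns a many-body problem into an exact flow equation. In applications the flow is truncated, and at strong coupling the resulting error is seldom known. A basic test case is the BCS-BEC crossover, whose standard description is the NSR theory [2].

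Tanizaki and Hatsuda [3] combined a regulator in the fermion propagator with one in the four-fermion vertex [4], and obtained the NSR theory from the resulting MR-FRG. Their derivation drops the higher vertices, the particle-hole channel and the self-energy feedback, with no bound on the error. Later work made truncated flows independent of the regulator [5], also with a flowing interaction [6], and added selected diagrams to the NSR theory [7,8]. The formal $1/N$ expansion identifies the NSR term as the first correction for $N$ flavors [9,10]. The series around the ladder approximation diverges, and its Borel resummation rests on an instanton analysis [11]. Stability and the thermodynamic limit of zero-range gases are studied in Ref. [12]. We know of no earlier bound on the error of the NSR theory for a degenerate resonant gas that survives the zero-range limit.

Here we derive such a bound from the untruncated flow. At every scattering length, including unitarity, and every temperature above the Thouless temperature, the pressure and density obey

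$$
P=NP_0+P_{\rm NSR}+\frac{P_1}{N}+o(N^{-1}),\qquad n=Nn_0+\partial_\mu P_{\rm NSR}+O(N^{-1/7}),\tag{1}
$$

uniformly in the cutoff and the volume. Here $P_0$ and $n_0$ refer to one free flavor, and $P_1$ is the term proposed diagrammatically in Ref. [7]. Our bounds on the pair propagator and the pressure also hold at $N=1$, far enough from the Thouless line.

Several tools come from earlier work. Lee–Yang zero-freeness for attractive fermions was proved in Ref. [13]. We need a version for arbitrary real propagators, which we derive from the theory of stable polynomials [14–16]. Spin-reflection positivity is due to Lieb [17], and a shifted action around the ladder is used in Ref. [11]. The combination of correlation inequalities, Schwinger–Dyson equations and a continuity argument follows Ref. [18]. The new steps are the matched flow, an inequality for fermion insertions, and the cutoff-independent estimates that these yield.

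Section 2 sets up the model and the flow. Section 3 proves the inequalities that close it. Section 4 states and proves the main theorem, and Section 5 discusses its scope.

## 2. Fermionic FRG with two matched regulators

Consider $N$ flavors of spin-1/2 fermions on a periodic cubic lattice of spacing $\ell$ and side $L$, with $L/\ell$ odd. We use units $\beta=2m=1$ and assume $\ell\le1\le L$. The grand-canonical Hamiltonian is

$$
H=\sum_{i,\sigma,\mathbf p}\xi_{\mathbf p}\,c^\dagger_{i\sigma\mathbf p}c_{i\sigma\mathbf p}-U\!\int\! d^3x\,\Phi^\dagger\Phi,\qquad \Phi=\frac1{\sqrt N}\sum_{i=1}^N b_i,\qquad b_i=\psi_{i\downarrow}\psi_{i\uparrow}.\tag{2}
$$

Here $\xi_{\mathbf p}=e_{\mathbf p}-\mu$, $e_{\mathbf p}=2\ell^{-2}\sum_{j=1}^3(1-\cos p_j\ell)$ and $\int d^3x=\ell^3\sum_{\mathbf x}$. The coupling $U>0$ is related to the scattering length by

$$
\frac1U=-\frac1{8\pi a_s}+\int_{\rm BZ}\frac{d^3p}{(2\pi)^3}\frac1{2e_{\mathbf p}} .
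$$

For $N=1$ this is the model of Ref. [3], with a lattice in place of the momentum cutoff. The zero-range limit is $\ell\to0$ at fixed $a_s$.

We discretize imaginary time with a step $\tau_0\le\ell^2$ and write $\int dx=\tau_0\ell^3\sum_x$. Let $\theta(x)\in(0,1]$ be the time component of $x$ modulo 1, so that $\theta(0)=1$. The free propagator is $G(x,y)=\pm g(x-y)$, with the plus sign for $\tau_x>\tau_y$, where

$$
g(x)=L^{-3}\sum_{\mathbf p}e^{i\mathbf p\cdot\mathbf x}\,e^{-\theta\xi_{\mathbf p}}\,[1-n_F(\xi_{\mathbf p})].
$$

The particle-particle bubble is $\Pi=g^2$. The bare interaction $V_\infty$ is $U$ times the delta function at $x=(\tau_0,\mathbf 0)$. Convolution is denoted by $*$, and inverses and determinants refer to convolution operators.

For a real matrix $G$ and a kernel $V\ge0$, define

$$
Z=\langle e^I\rangle_0,\qquad\langle\mathcal O\rangle=Z^{-1}\langle\mathcal O e^I\rangle_0,\qquad I=\int dx\,(\bar\Phi\Delta+\bar\Delta\Phi),\tag{3}
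$$

with $\bar b_i=\bar\psi_{i\uparrow}\bar\psi_{i\downarrow}$. The Wick expectation $\langle\cdot\rangle_0$ has contractions $\langle\psi(x)\bar\psi(y)\rangle_0=G(x,y)$ for each component and $\langle\Delta(x)\bar\Delta(y)\rangle_0=V(x-y)$. Since $e^I$ is a polynomial, these expectations are finite sums. The pair propagator is $D(x-z)=\langle\Delta(x)\bar\Delta(z)\rangle$.

For $V=V_\infty$, integrating out $\Delta$ gives Riemann sums for the Dyson series of (2). At fixed $\ell$ and $L$, Hölder's inequality for traces bounds the $j$th term by ${\rm const}^j/j!$. Hence, as $\tau_0\to0$,

$$
L^{-3}\ln Z\to P-NP_0,\qquad D(x)\to U\delta(x)+U^2\langle T\,\Phi(x)\Phi^\dagger(0)\rangle .
$$

Thus $-D/N$ is the part of the four-point vertex that is independent of the relative momenta. All estimates below are uniform in $\tau_0$.

The distance from the Thouless line is measured by

$$
r=\frac1U-\int\Pi\;\longrightarrow\;-\frac1{8\pi a_s}-\int\!\frac{d^3p}{(2\pi)^3}\left[\frac{\tanh(\xi_{\mathbf p}/2)}{2\xi_{\mathbf p}}-\frac1{2e_{\mathbf p}}\right],\tag{4}
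$$

where the arrow denotes $\tau_0\to0$, $L\to\infty$, $\ell\to0$. We assume $r>0$.

The two regulators are defined by

$$
G_{k_1}=\varphi_{k_1}G,\quad \varphi_k=\min(1,k^2\theta)^2,\qquad V_{k_2}^{-1}=V_\infty^{-1}-(\Pi-\Pi_{k_2}),\tag{5}
$$

with $g_k=\varphi_kg$ and $\Pi_k=g_k^2$. As in Ref. [3] we follow the diagonal $k_1=k_2=k$. The regulators themselves are different. The first removes short-time fermion propagation, and the second restores the lost part of the bubble. Because $0\le\Pi_k\le\Pi$ and $U\int\Pi<1$, the geometric series for $V_k$ converges and $V_k\ge0$.

At $k=0$ there is no fermion propagation, and $\Delta$ is a free field with the ladder propagator

$$
D_0=(V_\infty^{-1}-\Pi)^{-1}=(V_k^{-1}-\Pi_k)^{-1}.\tag{6}
$$

The second equality shows that the ladder approximation is independent of $k$. For $k\ge\tau_0^{-1/2}$ we have the full theory, which we label by $k=\infty$. Define

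$$
F_k=L^{-3}\ln\left[Z_k\det(V_kD_0^{-1})\right],\qquad P_{\rm NSR}=-L^{-3}\ln\det(1-V_\infty*\Pi).\tag{7}
$$

Then $F_0=0$ and $F_\infty=L^{-3}\ln Z_\infty-P_{\rm NSR}$. The flow of $F_k$ therefore generates exactly what the NSR theory omits.

Let $\psi$ denote one fermion component, and put

$$
\chi(x,y)=\psi(x)\bar\psi(y)-G_k(x,y),\qquad \Xi(y',y)=\Delta(y)\bar\Delta(y')\chi(y',y).
$$

Let $\partial$ be $\partial_k$ or $\partial_\mu$. In an unnormalized bosonic correlation function, varying $G_k$ inserts $2\iint\partial G_k(y',y)\,\Delta(y)\bar\Delta(y')\psi(y')\bar\psi(y)$. Varying $V_k$ inserts ${\rm Tr}(V_k\partial V_k^{-1})-\iint\bar\Delta\,(\partial V_k^{-1})\,\Delta$. Using $\partial V_k^{-1}=2G_k\,\partial G_k-\partial\Pi$ and $\partial_k\Pi=0$, we obtain the exact flow equations

$$
\partial_kD(x-z)=2\iint dy\,dy'\,\partial_kG_k(y',y)\,\langle\Delta(x)\bar\Delta(z)\,;\Xi(y',y)\rangle,\tag{8}
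$$

$$
\partial F_k=2\int dy\,\partial G_k(y',y)\,\langle\Xi(y',y)\rangle+[\partial\Pi*(D-D_0)](0).\tag{9}
$$

The semicolon denotes $\langle\mathcal O\mathcal O'\rangle-\langle\mathcal O\rangle\langle\mathcal O'\rangle$.

## 3. Formal aspects of the matched flow

### 3.1. Correlation inequalities

A *pair insertion* is one of $O=\Delta(x),\,b_i(x)$ or $\bar O=\bar\Delta(x),\,\bar b_i(x)$. We write $b$ for the pair field of the flavor of $\psi$. We also use the conditioned state

$$
\langle\mathcal O\rangle'=\langle\mathcal OW\rangle/\langle W\rangle,\qquad W=1+\Delta(y)\bar\Delta(y'),
$$

for arbitrary fixed points $y,y'$.

**Lemma 1.** *For real $G$ and $V\ge0$, every product $\mathcal O$ of pair insertions has a nonnegative expectation, and*

$$
\left|\langle OO'\bar O\bar O'\rangle^{1/2}-(\langle O\bar O\rangle\langle O'\bar O'\rangle)^{1/2}\right|\le(\langle O\bar O'\rangle\langle O'\bar O\rangle)^{1/2},\tag{10}
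$$

$$
\left|\langle O\bar O\,;\psi(x)\bar\psi(w)\rangle\right|\le\left(\langle O\bar O\rangle\langle O\bar b(w)\rangle\langle b(x)\bar O\rangle\right)^{1/2},\tag{11}
$$

$$
\langle\bar\psi_\uparrow(x)\bar\psi_\downarrow(w)\mathcal O\rangle^2\le\langle\bar b(x)\mathcal O\rangle\langle\bar b(w)\mathcal O\rangle.\tag{12}
$$

*The same holds for $\langle\cdot\rangle'$.*

*Proof.* For one free flavor, $\langle\prod_{x\in X}b(x)\prod_{y\in Y}\bar b(y)\rangle_0=(\det G_{XY})^2$. Expanding $e^I$ gives positivity and $Z\ge1$. The left side of (12) is the square of a positively weighted sum of products of two determinants, so (12) is the Cauchy–Schwarz inequality.

Call a polynomial *stable* if it has no zero when all variables have positive real part. By the Cauchy–Binet formula, the generating polynomial of one free flavor with diagonal sources $j,\bar j$ is

$$
\det(1+jG\bar jG^T)=\det j\,\det\bar j\,\det\begin{pmatrix}j^{-1}&G\\-G^T&\bar j^{-1}\end{pmatrix}.
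$$

The last matrix has a positive definite Hermitian part, so this polynomial is stable. The bosonic generating function $e^{jV\bar j}$ is the limit as $M\to\infty$ of the stable polynomials $\prod_{x,y}[1+V(x-y)j_x\bar j_y/M]^M$. Products, and substitutions of sums of variables, preserve stability.

By the Lieb–Sokal lemma [14], the operators $1+c\,\partial_u\partial_{u'}$ with $c\ge0$, and $1+j\partial_u$, send a stable polynomial to a stable polynomial or to zero. By Hurwitz's theorem, the same is true of setting a variable to zero and of taking limits. Zero never occurs here, since the constant term is at least 1.

Each vertex of $e^I$, and also $W$, is produced by the first operator followed by $u=u'=0$. Each insertion is produced by the second followed by $u=0$. Hence

$$
\big\langle(1+j_1O)(1+j_2O')(1+\bar j_1\bar O)(1+\bar j_2\bar O')\big\rangle
$$

is stable. Replacing $\bar j_1,\bar j_2$ by their inverses and clearing denominators gives a stable quadratic form with nonnegative coefficients. Such a form has exactly one positive eigenvalue [15, Theorem 5.3], so its $4\times4$ matrix has nonpositive determinant. The diagonal vanishes, and the determinant is a positive multiple of

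$$
t_1^2+t_2^2+t_3^2-2(t_1t_2+t_2t_3+t_3t_1),
$$

where $t_1,t_2,t_3$ are the three quantities under the square roots in (10). By Heron's factorization, their square roots obey the triangle inequality. This is (10).

For (11), append to the matrix $G$ of this flavor a copy $x^*$ of row $x$ and a copy $w^*$ of column $w$. Give their common entry the value $G(x,w)+s$. The matrix is still real, so (10) applies with $O'=b(x^*)$ and $\bar O'=\bar b(w^*)$. Expanding the determinants gives, for $\mathcal O=1$ or $O\bar O$,

$$
\langle b(x^*)\bar b(w^*)\mathcal O\rangle=s^2\langle\mathcal O\rangle+2s\langle\psi(x)\bar\psi(w)\mathcal O\rangle+\langle b(x)\bar b(w)\mathcal O\rangle .
$$

The right side of (10) does not depend on $s$. As $s\to\infty$, its left side tends to $|\langle O\bar O;\psi(x)\bar\psi(w)\rangle|/\langle O\bar O\rangle^{1/2}$, which proves (11). If $\langle O\bar O\rangle=0$, positivity for all real $s$ makes the left side of (11) vanish. ∎

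Apply (10) with $O'=\Delta(y)$ and $\bar O'=\bar\Delta(y')$, and use the triangle inequality in $\mathbb R^2$ and $\langle W\rangle\ge1$. This gives

$$
\left|\sqrt{\langle O\bar O\rangle'}-\sqrt{\langle O\bar O\rangle}\right|\le\left(\langle O\bar\Delta(y')\rangle\langle\Delta(y)\bar O\rangle\right)^{1/2}.\tag{13}
$$

### 3.2. Cutoff-independent norms

Fix $\mu_*$ and assume $\mu\le\mu_*$. The constants $c,C,C_0$ depend only on $\mu_*$. Let $|\mathbf x|$ be the spatial distance on the torus, and define

$$
\omega(x)=(1+|\mathbf x|)^4,\qquad \|f\|=\|\omega f\|_1+\|\theta^6f\|_\infty .
$$

The weight $\omega$ is submultiplicative and $\theta$ is subadditive. Therefore

$$
\|f*f'\|\le C\|f\|\,\|f'\|,\qquad\big\|\sqrt{|ff'|}\big\|\le(\|f\|\,\|f'\|)^{1/2},\qquad|f(0)|\le\|f\|.\tag{14}
$$

The norm allows a singularity at short forward times but bounds the kernel at backward times. By (14), it also bounds closed loops.

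Write $g=e^{\mu\theta}p_\theta-\tilde g$, where $p_\theta$ is the lattice heat kernel. It obeys $p_\theta\le C\theta^{-3/2}$, and its spatial moments of orders 2, 4 and 8 are at most $C\theta$. The symbol of $\tilde g$ is $e^{-\theta\xi}n_F(\xi)$. Each of its derivatives in $\mathbf p$ and $\mu$ has a Gaussian bound, uniformly in $\ell$ and $\theta$. Integration by parts and periodization show that $\tilde g$ and its $\mu$-derivatives are bounded and decay faster than any power. Hence

$$
\begin{gathered}
|g|\le C\theta^{-3/2},\qquad|\partial_\mu g|+|\partial_\mu^2g|\le C\theta^{-1/2},\\
\int d^3x\,\omega^2|\partial_\mu^jg|\le C\quad(j=0,1,2),\qquad\int(|\mathbf x|^2+|\mathbf x|^4)\,\Pi\le C .
\end{gathered}\tag{15}
$$

Put $\kappa=\max(k,1)$. We have $|g_k|\le C\min(k^3,\theta^{-3/2})$. For $k\ge1$, the derivative $\partial_k\varphi_k$ is at most $4/k$ and is supported in $\theta\le k^{-2}$. For $k\le1$ it is at most 4. Summing (15) over time gives

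$$
\begin{gathered}
\|g_k\|+\|\partial_\mu g_k\|+\|\partial_\mu\Pi\|+\|\partial_\mu^2\Pi\|+\|\omega g_k\|_{4/3}+\|\theta^3g_k\|_2\le C,\\
\|\Pi_k\|\le C\kappa,\qquad\|\partial_kg_k\|\le C\kappa^{-3}.
\end{gathered}\tag{16}
$$

The small parameter of the problem is $\epsilon$, defined by

$$
B=r^{-1}+r^{-7},\qquad\epsilon=\left[B(1+B)^5/N\right]^{1/2}.\tag{17}
$$

**Lemma 2.** $\|D_0\|\le C_0B$.

*Proof.* Expand $D_0$ as a sum over chains of bubbles, with $\int D_0=1/r$. The spatial steps are symmetric, so only terms even in each step contribute to the fourth moment. By (15), $\int|\mathbf x|^4D_0\le C(r^{-2}+r^{-3})$.

The chain without bubbles contributes $U\tau_0^5/\ell^3\le1/r$ to $\|\theta^6D_0\|_\infty$. For any other chain with bubble times $\theta_i$, we have $\theta\le3\sum_i\theta_i$. Expanding the sixth power bounds the sum of these chains by a fixed linear combination of

$$
D_0*(\theta^{j_1}\Pi)*D_0*\cdots*(\theta^{j_s}\Pi)*D_0,\qquad j_i\ge1,\quad\textstyle\sum_ij_i=6 .
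$$

Let $1/p_j=1-j/6$. For $j<6$, (15) gives $\|\theta^j\Pi\|_{p_j}^{p_j}\le C\int_0^1\theta^{(j-3)p_j+3/2}d\theta\le C$, since the smallest exponent is $-9/10$. Also $\|\theta^6\Pi\|_\infty\le C$. Young's inequality bounds each term by $Cr^{-s-1}$, with $s\le6$. ∎

### 3.3. Ultraviolet growth of the pair amplitude

For a polynomial $\mathcal O$ in $\Delta$ and $\bar\Delta$, integration by parts in the fermion fields gives

$$
\langle\Phi(x)\mathcal O\rangle=\int dy\,G_k(x,y)\langle\psi(x)\bar\psi(y)\Delta(y)\mathcal O\rangle,\tag{18}
$$

$$
\begin{aligned}
\langle\chi(x,y)\mathcal O\rangle&=-\frac1{\sqrt N}\int dw\,G_k(x,w)\langle\bar\psi_\uparrow(y)\bar\psi_\downarrow(w)\Delta(w)\mathcal O\rangle\\
&=-\frac1N\iint dw\,dw'\,G_k(x,w)G_k(w',y)\langle\psi(w')\bar\psi(w)\Delta(w)\bar\Delta(w')\mathcal O\rangle .
\end{aligned}\tag{19}
$$

Bosonic integration by parts gives $\langle\Delta\,\mathcal O\rangle=V_k*\langle\delta\mathcal O/\delta\bar\Delta+\Phi\,\mathcal O\rangle$. With (6) and (18) this becomes

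$$
\langle\Delta(x)\mathcal O\rangle=\int dx'\,D_0(x-x')\left[\Big\langle\frac{\delta\mathcal O}{\delta\bar\Delta(x')}\Big\rangle+\int dy\,G_k(x',y)\langle\chi(x',y)\Delta(y)\mathcal O\rangle\right].\tag{20}
$$

Define $A(x-z)=\langle\Phi(x)\bar\Delta(z)\rangle\ge0$ and $\rho(x-y)=|\langle\chi(x,y)\rangle|$. The equation $D=V_k+V_k*A$ and its conjugate show that $\langle\Delta(x)\bar\Phi(z)\rangle=A(x-z)$ as well. By flavor symmetry, $\langle b\bar\Delta\rangle=\langle\Delta\bar b\rangle=A/\sqrt N$.

**Lemma 3.** *Suppose that $\epsilon\le c$ and that $\|D\|\le2C_0B$ at scale $k$. Then*

$$
\|A\|\le C\kappa B,\qquad\|\rho\|_\infty\le C\kappa^{3/2}B/N,\qquad\|D-D_0\|\le C\kappa\epsilon B.\tag{21}
$$

*Proof.* Equations (19) and (12) give

$$
\rho\le N^{-1}\sqrt{A(0)}\;\big(|g_k|*\sqrt A\big).\tag{22}
$$

Thus $\|\rho\|_\infty\le N^{-1}\|g_k\|_2\|A\|\le C\kappa^{1/2}\|A\|/N$.

Next we bound $\|g_k\rho\|$. Young's inequality gives

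$$
\big\|\omega g_k\,(|g_k|*\sqrt A)\big\|_1\le\|\omega g_k\|_{4/3}\|g_k\|_{4/3}\|A\|_1^{1/2}.
$$

For the supremum, use $\theta^6|g_k|\le C\theta^3$ and

$$
\theta^3(|g_k|*\sqrt A)\le4\|\theta^3g_k\|_2\|A\|_1^{1/2}+4\|g_k\|_1\|\theta^6A\|_\infty^{1/2}.
$$

Together with (16) and (22), these show that $\|g_k\rho\|\le C\|A\|/N$.

Put $R=A-\Pi_k*D$. By (18), $R(x-z)=\int dy\,G_k(x,y)\langle\chi(x,y)\Delta(y)\bar\Delta(z)\rangle$. Inequality (11) and the Cauchy–Schwarz inequality give

$$
|R|\le(|g_k|\rho)*D+\left[N^{-1}A(0)\,\|g_k\|_1\;A\,(|g_k|*D)\right]^{1/2}.\tag{23}
$$

By (14), $\|R\|\le C(B/N)^{1/2}\|A\|$, and this is at most $\|A\|/2$ when $c$ is small. All norms are finite on the lattice, so $\|A\|\le2\|\Pi_k*D\|\le C\kappa B$. Finally, (20) gives $D-D_0=D_0*R$, and $B^{3/2}N^{-1/2}\le\epsilon$. ∎

The last bound in (21) grows with $k$. The flow equation is what removes this growth.

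## 4. NSR theory from the untruncated flow

With $\Sigma(y,y')=D_0(y-y')G(y',y)$, define

$$
P_1=-L^{-3}\,{\rm Tr}(\Sigma G\Sigma G).
$$

**Theorem.** *Let $\mu\le\mu_*$, $\ell\le1\le L$ and $r>0$. There are constants $c,C>0$, depending only on $\mu_*$, such that for every $N\ge1$ with $\epsilon\le c$ the model (2) satisfies*

$$
\text{(a)}\quad\|D_\infty-D_0\|\le C\epsilon B,\qquad\qquad\text{(b)}\quad|P-NP_0-P_{\rm NSR}|\le CB^2/N .
$$

*For each $r_0>0$, as $N\to\infty$, uniformly in $r\ge r_0$, $\mu\le\mu_*$, $\ell$ and $L$,*

$$
\text{(c)}\quad n=Nn_0+\partial_\mu P_{\rm NSR}+O(N^{-1/7}),\qquad\text{(d)}\quad P=NP_0+P_{\rm NSR}+P_1/N+o(1/N).
$$

Here $\partial_\mu P_{\rm NSR}=(\partial_\mu\Pi*D_0)(0)$ is the fluctuation term of the NSR number equation [2,3]. Part (a) includes Tan's contact, which is proportional to $D_\infty(0)$.

### 4.1. Flow of the four-point vertex

Assume the hypotheses of Lemma 3. For the integrand of (8), abbreviate

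$$
d=D(x-z),\qquad q=D(y-y'),\qquad u=D(x-y'),\qquad v=D(y-z),
$$

$$
\alpha=\frac{A(0)}{\sqrt N}+\|\rho\|_\infty,\qquad X=\frac{A(x-y)}{\sqrt N}+\alpha u,\qquad Y=\frac{A(y'-z)}{\sqrt N}+\alpha v .
$$

Let $\mathcal O=\Delta(x)\bar\Delta(z)$ and $\chi=\chi(y',y)$. Since $\Xi=(W-1)\chi$ and $\langle W\rangle=1+q$,

$$
\langle\mathcal O;\Xi\rangle=(1+q)\left[\langle\mathcal O;\chi\rangle'+(\langle\mathcal O\rangle'-d)\langle\chi\rangle'\right]-\langle\mathcal O;\chi\rangle .
$$

Inequality (13) gives

$$
\big|\sqrt{\langle\mathcal O\rangle'}-\sqrt d\,\big|\le\sqrt{uv},\qquad\langle\Delta(x)\bar b(y)\rangle'\le2X,\qquad\langle b(y')\bar\Delta(z)\rangle'\le2Y .
$$

Inequality (11) gives

$$
|\langle\chi\rangle'|\le\|\rho\|_\infty+\frac{A(0)}{\sqrt N}\frac{\sqrt q}{1+q}\le\alpha .
$$

Now apply (11) to $\langle\mathcal O;\chi\rangle'$ and $\langle\mathcal O;\chi\rangle$, and use $\alpha\sqrt{uv}\le\sqrt{XY}$. The result is

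$$
|\langle\mathcal O;\Xi\rangle|\le5(1+q)\big(\sqrt d+\sqrt{uv}\big)\sqrt{XY}.\tag{24}
$$

Only two-point functions remain on the right, so the hierarchy is closed.

Let $k\ge2$. On the support of $\partial_kG_k(y',y)$ we have $\theta(y'-y)\le1/4$. The pair line $q$ therefore runs backward, with $\theta(y-y')\ge3/4$, and $q\le CB$. By Lemma 3,

$$
S:=N^{-1/2}\|A\|+\alpha\|D\|\le Ck^{3/2}B(1+B)N^{-1/2}.
$$

We estimate the two terms of (24) separately.

For the term with $\sqrt{uv}$, use $2\sqrt{uvXY}\le uY+Xv$. Integration against $|\partial_kg_k|$ gives at most

$$
\|\partial_kg_k\|_1\,N^{-1/2}\,D*A+\alpha\,D*|\partial_kg_k|*D,
$$

whose norm is at most $Ck^{-3}BS$.

For the term with $\sqrt d$, fix $\zeta=y'-y$. Then $X$ is a function of $x-y$ and $Y$ is a function of $y-z$, with $\|\omega X\|_1,\|\omega Y\|_1\le\omega(\zeta)S$. The $y$ integral is $\sqrt D\,(\sqrt X*\sqrt Y)$. The Cauchy–Schwarz inequality gives $\|\sqrt X*\sqrt Y\|_\infty\le\omega(\zeta)S$. Since $\int\omega^{-1}\le C$, it also gives $\|\sqrt X\|_1\le C\|\omega X\|_1^{1/2}$, and likewise for $Y$. Using $\sqrt{\omega(x+x')}\le C(\sqrt{\omega(x)}+\sqrt{\omega(x')})$ and Young's inequality, we find

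$$
\big\|\sqrt\omega\,(\sqrt X*\sqrt Y)\big\|_2\le C\omega(\zeta)S .
$$

Hence $\|\sqrt D\,(\sqrt X*\sqrt Y)\|\le CB^{1/2}\omega(\zeta)S$. The remaining integral over $\zeta$ contributes $\|\omega\,\partial_kg_k\|_1\le Ck^{-3}$.

Adding the two terms gives

$$
\|\partial_kD\|\le C(1+B)(B+B^{1/2})\,k^{-3}S\le C\epsilon B\,k^{-3/2}\qquad(k\ge2),\tag{25}
$$

which is integrable at infinity.

Use (21) for $k\le2$ and (25) for $k\ge2$. As long as $\|D\|\le2C_0B$ along the flow, we get $\|D-D_0\|\le C\epsilon B$. Choose $c$ so that this is at most $C_0B/2$. The kernel $D$ is Lipschitz in $k$ and starts at $D_0$, so by Lemma 2 its norm never reaches $2C_0B$. Therefore (21) and

$$
\|D-D_0\|\le C\epsilon B\tag{26}
$$

hold for every $k$. Letting $\tau_0\to0$ proves (a).

### 4.2. Flow of the free energy

Apply the first form of (19) to $\langle\Xi\rangle$, then (12), and then (10) to each of the two factors. With $D_w=D(w-y')$, we obtain

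$$
|\langle\Xi(y',y)\rangle|\le\frac1N\int dw\,|g_k(y'-w)|\left[\sqrt{A(0)q}+\sqrt{A(y-w)D_w}\right]\left[\sqrt{A(0)D_w}+\sqrt{A(w-y)q}\right].
$$

Multiply out and apply the Cauchy–Schwarz inequality in $w$. The four integrals are bounded by

$$
\begin{aligned}
A(0)\left[q\,\|g_k\|_1\,(|g_k|*D)(0)\right]^{1/2}&\le C\kappa B^{3/2}\sqrt q,\\
q\,\sqrt{A(0)}\;\|g_k\|_2\,\|A\|_1^{1/2}&\le C\kappa^{3/2}Bq,\\
\left[A(0)\,(\Pi_k*D)(0)\,(A*D)(y-y')\right]^{1/2}&\le C\kappa B\sqrt{(A*D)(y-y')},\\
\left[q\,(\Pi_k*D)(0)\,(A*A)(0)\right]^{1/2}&\le C\kappa^{3/2}B^{3/2}\sqrt q .
\end{aligned}
$$

Their sum is at most $C\kappa^{3/2}[B^2+E(y-y')]$, where $E=BD+\kappa^{-1}A*D$ satisfies $\|E\|\le CB^2$. By (14), for any kernel $f$,

$$
\int dy\,|f(y'-y)|\,|\langle\Xi(y',y)\rangle|\le C\kappa^{3/2}B^2\|f\|/N.\tag{27}
$$

Taking $f=\partial_kg_k$ in (9) gives $|\partial_kF_k|\le C\kappa^{-3/2}B^2/N$. Hence

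$$
|F_\infty-F_k|\le C\kappa^{-1/2}B^2/N.\tag{28}
$$

The case $k=0$ proves (b).

### 4.3. Number equation from the free energy

From here on the constants may also depend on $r_0$. Equations (9), (16), (26) and (27) give

$$
|\partial_\mu F_k|\le C\left(N^{-1/2}+k^{3/2}/N\right)\qquad(k\ge1).
$$

Since $|\partial_\mu r|\le C$, we have $r\ge r_0/2$ on $[\mu-\nu,\mu+\nu]$ for small $\nu$. We use the preceding estimates on this interval, with $\mu_*+1$ in place of $\mu_*$. With (28),

$$
|F_\infty(\mu\pm\nu)-F_\infty(\mu)|\le C\left[k^{-1/2}/N+\nu\,(N^{-1/2}+k^{3/2}/N)\right].
$$

This survives the limit $\tau_0\to0$.

Moreover, $\partial_\mu^2P_0\le C$, and

$$
\partial_\mu^2P_{\rm NSR}=\left(\partial_\mu^2\Pi*D_0+\partial_\mu\Pi*D_0*\partial_\mu\Pi*D_0\right)(0)
$$

is bounded by (14), (16) and Lemma 2. The exact pressure is convex in $\mu$, so $n=\partial_\mu P$ lies between its backward and forward difference quotients. Thus

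$$
|n-Nn_0-\partial_\mu P_{\rm NSR}|\le C\left[N\nu+\frac{k^{-1/2}}{N\nu}+N^{-1/2}+\frac{k^{3/2}}N\right].
$$

Choosing $k=N^{4/7}$ and $\nu=N^{-8/7}$ proves (c).

### 4.4. First correction to the NSR pressure

Fix $k$, and let $C_k$ denote constants that may grow with $k$. The kernels $g_k$ and $\rho$ are bounded by $C_k$. Equation (23) then gives $A\le C_k(1+\sqrt A)$, so $A\le C_k$.

Write $\langle\mathcal O(W-1)\chi\rangle=(1+q)\langle\mathcal O\chi\rangle'-\langle\mathcal O\chi\rangle$ and use (11) and (13) as in Section 4.1. For $\chi$ at arbitrary points this gives

$$
|\langle\Delta(x)\bar\Delta(z)\Delta(y)\bar\Delta(y')\chi\rangle|\le C_kN^{-1/2}(1+q)\left[d+(1+u)(1+v)\right].\tag{29}
$$

Each monomial on the right is a product of propagators $D$ along the edges of a forest on the four points.

The second form of (19) turns (9) into

$$
N\partial_kF_k=-2\int dy\,dw\,dw'\,\partial_kG_k(y',y)\,G_k(y',w)\,G_k(w',y)\,\langle\psi(w')\bar\psi(w)\Delta(y)\Delta(w)\bar\Delta(y')\bar\Delta(w')\rangle .
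$$

We make three replacements in this formula.

1. Replace $\psi(w')\bar\psi(w)$ by $G_k(w',w)$. The error is bounded by (29).
2. Use (20) to replace the four-boson function by $D_0(y-y')D(w-w')+D_0(y-w')D(w-y')$. The error is again bounded by (29), with one extra point attached to $y$ by the integrable kernel $D_0*|g_k|$.
3. Replace $D$ by $D_0$. The error is bounded by (26).

The three explicit fermion lines are bounded and integrable, and they connect $y,y',w,w'$. Each forest in an error term can therefore be completed to a spanning tree by some of these lines. Integrate along that tree and bound the remaining fermion lines by their suprema. Each error is then at most $C_kN^{-1/2}$.

What remains is $\partial_kP_1[G_k]$, where $P_1[G_k]$ is $P_1$ with $G$ replaced by $G_k$ and $D_0$ unchanged. Integrating from 0 gives

$$
|NF_k-P_1[G_k]|\le C_kN^{-1/2}.
$$

On a fixed lattice the flow ends at finite $k$, so we may let $N\to\infty$ in (28). This gives $|P_1-P_1[G_k]|\le Ck^{-1/2}$, with the same uniform constant. Consequently

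$$
|NF_\infty-P_1|\le Ck^{-1/2}+C_kN^{-1/2}.
$$

Letting $\tau_0\to0$, then $N\to\infty$, and finally $k\to\infty$ proves (d). ∎

### 4.5. Thouless criterion

By (a), $\int D_\infty\le r^{-1}+C\epsilon B$ for all $\ell$ and $L$. The static pair susceptibility is therefore bounded in the volume. By the Falk–Bruch inequality [19], this excludes off-diagonal long-range order of $\Phi$.

For $r\le1$, the hypothesis $\epsilon\le c$ holds once $r\ge CN^{-1/42}$. At fixed $\mu$ and $a_s$, the continuum form of (4) vanishes linearly at a positive Thouless temperature $T_{\rm Th}$. The normal phase of the zero-range gas thus extends down to at least $T_{\rm Th}+O(N^{-1/42})$.

The theorem cannot be extended to $r<0$. For real $\phi$, the operator inequality

$$
-U\Phi^\dagger\Phi\le-\sqrt N\,\phi\,(\Phi+\Phi^\dagger)+N\phi^2/U
$$

gives the usual BCS bound $P\ge N(P_0-r\phi^2-C\phi^4)$. For $r<0$, the difference $P-NP_0$ is therefore at least of order $N$.

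## 5. Summary and perspectives

We have derived the NSR theory from a two-regulator flow with no truncation and with error bounds that hold in the zero-range limit. The matched regulators remove the ladder contribution from the flow, and inequality (24) bounds the rest. At large $N$ the result covers the entire crossover above the Thouless line, including the degenerate unitary gas. It also fixes the first term of the pressure beyond the NSR theory.

The result has limits. For $N=1$, the condition $\epsilon\le c$ requires large $r$. This holds at weak attraction for any fixed $\beta\mu$, and at any scattering length for sufficiently negative $\beta\mu$. It does not reach the two-component unitary gas near its transition. Our bounds apply to every limit point as $\ell\to0$, but we have not proved that this limit is unique at fixed $N$.

The exponents $1/2$, $1/7$ and $1/42$ are probably not optimal, since the formal expansion suggests 1 in each case. Proving the $1/N$ shift of the critical temperature would require estimates that remain uniform as $r\to0$. The Gorkov–Melik-Barkhudarov correction [8] also lies outside the present result. Both are natural next problems for the matched flow.
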